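\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[The sharp exponent for H\"older homotopy groups]
{The sharp exponent for H\"older homotopy groups of the Heisenberg groups}
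\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the H\"older homotopy group $\pi^\gamma_{4n-1}(\Hh^{2n})$ is
nontrivial if and only if $\gamma\geq\frac{2n+1}{2n+2}$. Haj\l{}asz, Mirra and
Schikorra had proved nontriviality for $\gamma>\frac{4n+1}{4n+2}$. More
generally, all the groups $\pi_k^\gamma(\Hh^n)$ vanish for
$\gamma<\frac{n+1}{n+2}$. For $\gamma\geq\frac{n+1}{n+2}$ they are nontrivial in
the degrees $k=n+l(n-1)$, $l\geq0$, and, when $n=2$, they contain
$\pi_k(\Sph^2)$. We also obtain Gromov's non-embedding theorem at the critical
exponent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S1}

In this paper we find the exact H\"older exponent at which the Heisenberg group
$\Hh^n$ acquires nontrivial homotopy groups. This introduction describes the
results and the ideas. The full statement is Theorem~\ref{main}.

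The groups $\pi_k^\gamma(\Hh^n)$, $0<\gamma\leq1$, are formed from
$\gamma$-H\"older mappings and $\gamma$-H\"older homotopies. Throughout the
paper we write
$$
\gamma_n=\frac{n+1}{n+2}.
$$
Haj\l{}asz, Mirra and Schikorra \cite[Section~10]{HMS} proved that
\begin{equation}\label{old}
\pi_{4n-1}^\gamma(\Hh^{2n})\neq0\qquad\text{for }\gamma>\frac{4n+1}{4n+2},
\end{equation}
extending a Lipschitz result of Haj\l{}asz, Schikorra and Tyson \cite{HST}. We
show that
\begin{equation}\label{new}
\pi_{4n-1}^\gamma(\Hh^{2n})\neq0
\qquad\text{if and only if}\qquad\gamma\geq\frac{2n+1}{2n+2}.
\end{equation}
This is a case of a more general result: for all $n\geq1$ and $l\geq0$,
\begin{equation}\label{new2}
\pi_{n+l(n-1)}^\gamma(\Hh^{n})\neq0
\qquad\text{if and only if}\qquad\gamma\geq\gamma_n .
\end{equation}
Below $\gamma_n$ the groups vanish in every degree. We also detect torsion:
$\pi_k(\Sph^2)$ embeds into $\pi_k^\gamma(\Hh^2)$ for every $k$ and every
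$\gamma\geq\frac34$.

Let us compare this with what was known besides \eqref{old}. Nontriviality of
$\pi_n^\gamma(\Hh^n)$ for $\gamma>\gamma_n$ goes back to Gromov
\cite[3.1.A]{Gromov}; see \cite{HS,HMS}. The case $n=1$, $\gamma=\frac23$ is
listed as open in \cite{HMS}, and \eqref{new2} settles it. According to
\cite[Section~10]{HMS}, the case $\gamma=1$ of \eqref{new2} is proved in a
forthcoming paper, whose authors were working on a H\"older version, and Manin
has a similar Lipschitz result. In the opposite direction, Wenger and Young
\cite{WY}, building on \cite{LWY}, proved that $\pi_1^\gamma(\Hh^1)=0$ for
$\gamma<\frac23$. Recently Schikorra \cite{Sch} used convex integration to fill
smooth horizontal spheres in every $\Hh^n$ with some exponent larger than
$\frac12$. For $n$-spheres in $\Hh^n$, $n\geq2$, his range is $\gamma<\frac35$.
Our fillings exist for all $\gamma<\gamma_n$ and for all $\gamma$-H\"older
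spheres of any dimension.

Section~\ref{S3} deals with the critical exponent. If $F:\R^{n+1}\to\Hh^n$ is
$\gamma$-H\"older, the estimates of \cite{HS,HMS} bound certain Jacobians of the
mollifications $F_\eps$ by $C\eps^{(n+2)\gamma-(n+1)}$. For $\gamma=\gamma_n$
this bound does not tend to zero. It only gives a limit $J_F\in L^\infty$. We
prove that nevertheless $J_F=0$. Otherwise a blow-up of $F$ has a constant
nonzero Jacobian, and so it meets a large family of Legendrian submanifolds with
positive intersection numbers only. Positivity forces a projection of a second
blow-up to cover a neighborhood of the origin. But since $\gamma_n<1$, the second
blow-up can be chosen so that this projection lies in a half-space.

In Section~\ref{S4} we deduce that $\Psi\circ F$ has local degree zero for every
continuous $\Psi:\Hh^n\to\R^{n+1}$. In particular, there is no
$\gamma_n$-H\"older embedding of an $(n+1)$-ball into $\Hh^n$.

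Section~\ref{S5} shows that, for $\gamma<\gamma_n$, every $\gamma$-H\"older
mapping from a subset of $\R^m$ to $\Hh^n$ extends to $\R^m$. We carry the
self-similar construction of Wenger and Young \cite{WY} from $\Hh^1$ to $\Hh^n$
by means of Young's filling inequalities \cite{Y1,Y2}, and combine it with a
Whitney extension.

In Section~\ref{S6} we turn the vanishing of the degree into an obstruction in
all dimensions. The proof of \eqref{old} in \cite{HMS} estimates the Hopf
integral on a $4n$-dimensional domain, and its exponent reflects that dimension.
We use analysis only on the $(n+1)$-simplices of a triangulation of a filling in
$\Hh^n$. The higher simplices are handled by obstruction theory in a wedge of
Eilenberg--MacLane spaces, which costs no regularity.

Section~\ref{S2} fixes coordinates and collects the background facts.

\section{Preliminaries}\label{S2}

\subsection{Notation}
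The letter $C$ denotes constants that may change from line to line. We write
$\B^m$ for the open unit ball, $|E|$ for Lebesgue measure and $\mathcal H^n$ for
Hausdorff measure. The space $C^{0,\gamma}(E;\Hh^n)$ consists of the mappings
with finite H\"older seminorm $[F]_\gamma$ with respect to the Kor\'anyi metric
$d_K$.

\subsection{The Heisenberg group}
We use coordinates $(x,y,u)\in\R^n\times\R^n\times\R$ on $\Hh^n$ in which the
product, the dilations and the contact form are
\begin{gather*}
(x,y,u)(x',y',u')=(x+x',\,y+y',\,u+u'+y\cdot x'),\\
\delta_\rho(x,y,u)=(\rho x,\rho y,\rho^2u),\qquad\theta=du-y\cdot dx .
\end{gather*}
They are related to the coordinates $(x,y,t)$ of \cite{HMS} by $4u=t+2x\cdot y$.
The forms $dx_j$, $dy_j$, $\theta$ are left invariant, and
$d\theta=\omega:=\sum_jdx_j\wedge dy_j$. The metric $d_K$ is left invariant and
$\delta_\rho$ multiplies it by $\rho$. It induces the Euclidean topology, its
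closed balls are compact, and the identity $\Hh^n\to\R^{2n+1}$ is Lipschitz on
bounded sets.

Left translations and dilations are affine maps of $\R^{2n+1}$. Hence they
commute with convex combinations, and with the mollification
$F_\eps=F*\eta_\eps$. Here $\eta\geq0$ is a fixed smooth radial kernel of
integral one, supported in the unit ball.

The next estimate is that of \cite[Lemma~2.2]{HS} and \cite[Section~7]{HMS},
with the scale treated as an additional variable.

\begin{lemma}\label{moll}
Let $\Omega\subset\R^m$ be open and let $F:\Omega\to\Hh^n$ satisfy
$[F]_\gamma\leq\Lambda$. Then $\widehat F(p,s)=F_s(p)$, defined for
$0<s<\dist(p,\partial\Omega)$, satisfies
$$
|\widehat F^*dx_j|+|\widehat F^*dy_j|\leq C\Lambda s^{\gamma-1},
\qquad
|\widehat F^*\theta|\leq C\Lambda^2s^{2\gamma-1}.
$$
\end{lemma}

\begin{proof}
Fix $(p,s)$. After a left translation, $F(p)=0$. On $B(p,s)$ the components of
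$F$ then satisfy $|x|+|y|\leq C\Lambda s^\gamma$ and
$|u|\leq C\Lambda^2s^{2\gamma}$. The first derivatives of $\eta_s(p-\cdot)$ in
$(p,s)$ have $L^1$ norm at most $C/s$. So at $(p,s)$ the components of
$\widehat F$ satisfy $|y|\leq C\Lambda s^\gamma$,
$|dx|+|dy|\leq C\Lambda s^{\gamma-1}$ and $|du|\leq C\Lambda^2s^{2\gamma-1}$.
\end{proof}

\subsection{Primitive forms}
Let $\cP=\{\xi\in\bigwedge^n(\R^{2n})^*:\omega\wedge\xi=0\}$. For a symmetric
$n\times n$ matrix $A$ put
$$
\lambda_A=(dy_1-(A\,dx)_1)\wedge\dots\wedge(dy_n-(A\,dx)_n).
$$
The following facts are classical.

\begin{lemma}\label{alg}
{\rm(a)} Multiplication by $\omega$ is an isomorphism from
$\bigwedge^{n-1}(\R^{2n})^*$ onto $\bigwedge^{n+1}(\R^{2n})^*$.

{\rm(b)} The covectors $\lambda_A$ span $\cP$.
\end{lemma}

\begin{proof}
Part (a) is the Lefschetz isomorphism \cite[Lemma~2.9]{HMS}. For (b), symmetry of
$A$ gives $\omega=\sum_jdx_j\wedge(dy_j-(A\,dx)_j)$, so $\lambda_A\in\cP$. The
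subspaces spanned by the factors of the $\lambda_A$ are dense among the
Lagrangian subspaces of $(\R^{2n})^*$. Hence the span of the $\lambda_A$ is also
the span of the wedge products of bases of all Lagrangian subspaces. It is
therefore invariant under the symplectic group, which acts irreducibly on $\cP$
\cite[Theorem~17.5]{FH}.
\end{proof}

\subsection{Degree}
For $U\subset\R^{n+1}$ bounded and open, $P\in C(\overline U;\R^{n+1})$ and
$w\notin P(\partial U)$, let $\deg(P,U,w)$ be the Brouwer degree; see \cite{FG}.
It is unchanged by small uniform perturbations of $P$ and $w$, it is additive in
$U$ and satisfies excision, and it vanishes if $w\notin P(U)$. Write $dw$ for the
volume form of the target. If $P$ is smooth near $\overline U$ and $\psi$ is
continuous, then
\begin{equation}\label{cov}
\int_UP^*(\psi\,dw)=\int_{\R^{n+1}}\psi(w)\deg(P,U,w)\,dw,
\end{equation}
provided $U$ is a ball or $\supp\psi\cap P(\partial U)=\varnothing$.

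Note that $n/\gamma_n<n+1$. Thus a $\gamma_n$-H\"older image of an
$n$-dimensional sphere or finite polyhedron has measure zero in $\R^{n+1}$.

\section{Distributional Jacobian at the critical exponent}\label{S3}

In this section $\gamma=\gamma_n$, the set $\Omega\subset\R^{n+1}$ is open, and
$F:\Omega\to\Hh^n$ satisfies $[F]_\gamma\leq\Lambda$. Observe that
\begin{equation}\label{crit}
(2\gamma-1)+n(\gamma-1)=0.
\end{equation}

\subsection{The Jacobian and blow-ups}
Define a function $J_F^\eps$ with values in the dual space $\cP^*$ by
$$
F_\eps^*(\theta\wedge\xi)=\langle J_F^\eps,\xi\rangle\,
dp_1\wedge\dots\wedge dp_{n+1},\qquad\xi\in\cP .
$$
Lemma~\ref{moll} and \eqref{crit} give $|J_F^\eps|\leq C\Lambda^{n+2}$. The next
lemma uses the Stokes theorem in one more dimension, in the spirit of Brezis and
Nguyen \cite{BN}.

\begin{lemma}\label{cauchy}
Let $\xi:\Hh^n\to\cP$ be smooth and bounded, and assume that the form
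$\theta\wedge\xi$ is closed. If $B\Subset\Omega$ is a ball and
$0<\eps'<\eps<\dist(B,\partial\Omega)$, then
$$
\Big|\int_BF_\eps^*(\theta\wedge\xi)-\int_BF_{\eps'}^*(\theta\wedge\xi)\Big|
\leq C\Lambda^{n+2}\|\xi\|_\infty\mathcal H^n(\partial B)\,\eps .
$$
\end{lemma}

\begin{proof}
By the Stokes theorem on $B\times[\eps',\eps]$, the difference is, up to sign,
the integral of $\widehat F^*(\theta\wedge\xi)$ over
$\partial B\times[\eps',\eps]$. By Lemma~\ref{moll} and \eqref{crit}, this form
is bounded by $C\Lambda^{n+2}\|\xi\|_\infty$.
\end{proof}

For $q\in\Omega$ and $r>0$ let
$$
F^{q,r}(p)=\delta_{r^{-\gamma}}\big(F(q)^{-1}F(q+rp)\big).
$$
Then $F^{q,r}(0)=0$ and $[F^{q,r}]_\gamma\leq\Lambda$. By the Arzel\`a--Ascoli
theorem, along some sequence $r_i\to0$ these mappings converge locally uniformly
to a mapping $G\in C^{0,\gamma}(\R^{n+1};\Hh^n)$. We call any such $G$ a
\emph{blow-up} of $F$ at $q$.

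\begin{proposition}\label{jac}
There is $J_F\in L^\infty(\Omega;\cP^*)$ such that $J_F^\eps\to J_F$ weakly-$*$
on every open $U\Subset\Omega$ as $\eps\to0$. If $G$ is a blow-up of $F$ at a
Lebesgue point $q$ of $J_F$, then $J_G\equiv J_F(q)$.
\end{proposition}

\begin{proof}
For constant $\xi\in\cP$ we have $d(\theta\wedge\xi)=\omega\wedge\xi=0$. By
Lemma~\ref{cauchy}, $\int_BJ_F^\eps$ converges for every ball $B\Subset\Omega$.
The family $J_F^\eps$ is bounded, and a bounded function is determined by its
integrals over balls. So the weak-$*$ limit exists, and
\begin{equation}\label{rate}
\Big|\int_B(J_F-J_F^\eps)\Big|\leq C\Lambda^{n+2}\mathcal H^n(\partial B)\,\eps .
\end{equation}
The form $\theta\wedge\xi$ is left invariant and homogeneous of degree $n+2$.
Since $\gamma(n+2)=n+1$, we get $J^\eps_{F^{q,r}}(p)=J_F^{r\eps}(q+rp)$, and
hence
\begin{equation}\label{scale}
J_{F^{q,r}}(p)=J_F(q+rp).
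\end{equation}
For fixed $\eps$, $J^\eps_{F^{q,r_i}}\to J_G^\eps$ locally uniformly. Apply
\eqref{rate} to $F^{q,r_i}$ and to $G$, and let first $i\to\infty$ and then
$\eps\to0$. This gives $\int_BJ_G=\lim_i\int_BJ_{F^{q,r_i}}=|B|\,J_F(q)$ for
every ball $B$.
\end{proof}

The main result of this section is the following.

\begin{theorem}\label{zero}
If $\Omega\subset\R^{n+1}$ is open and $F\in C^{0,\gamma_n}(\Omega;\Hh^n)$, then
$J_F=0$ almost everywhere.
\end{theorem}

\begin{remark}
Intersecting with families of horizontal submanifolds is Gromov's method
\cite[3.1]{Gromov}. The reduction to a constant Jacobian is modeled on the
blow-up of sets of finite perimeter in \cite{FSSC}. The volume count in Step~3
of the proof is of the kind used for regular mappings in \cite{DS}. No theorem
from these works is needed in the proof.
\end{remark}

\subsection{Mappings with constant Jacobian}\label{const}
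Fix $\tau\in\cP^*$ and a symmetric matrix $A$ such that
$c:=\langle\tau,\lambda_A\rangle>0$. Choose $\eps_0>0$ so that
$\langle\tau,\lambda_{A+A'}\rangle>0$ for all symmetric $A'$ with
$|A'|\leq\eps_0$. We call $h\in C_c^\infty(\R^n)$ \emph{admissible} if
$|D^2h|\leq\eps_0$. Define $\Pi_h=(b,a):\Hh^n\to\R\times\R^n$ by
$$
a=y-Ax-\nabla h(x),\qquad b=u-\tfrac12x\cdot Ax-h(x)-a\cdot x .
$$
The fiber of $\Pi_h$ over $(b,a)$ is the $1$-jet graph of the function
$\frac12x\cdot Ax+h(x)+a\cdot x+b$. Since $db=\theta-x\cdot da$, we have
\begin{equation}\label{P1}
\Pi_h^*(dw)=\theta\wedge\lambda_{A+D^2h(x)} .
\end{equation}
The next three identities follow by substitution. Over an open set on which
$h(x)=b_0+a_0\cdot x$,
\begin{equation}\label{P2}
\Pi_h=\Pi_0-(b_0,a_0).
\end{equation}
If $h$ is admissible, then so is $h_\rho(x)=\rho^2h(x/\rho)$, and
\begin{equation}\label{P3}
\Pi_{h_\rho}\circ\delta_\rho=S_\rho\circ\Pi_h,
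\qquad\text{where }S_\rho(b,a)=(\rho^2b,\rho a).
\end{equation}
For $g,g'\in\Hh^n$,
\begin{equation}\label{P4}
\Pi_0(gg')=T_g(\Pi_0(g')),
\qquad\text{where }T_g(b,a)=\Pi_0(g)+(b-x(g)\cdot a,\,a).
\end{equation}
The affine map $T_g$ has determinant one. So \eqref{P3} and \eqref{P4} show that
closed Kor\'anyi balls satisfy
\begin{equation}\label{P5}
|\Pi_0(\overline B_K(g,\rho))|=C_A\,\rho^{n+2}.
\end{equation}

\begin{lemma}\label{pos}
Let $G\in C^{0,\gamma}(\R^{n+1};\Hh^n)$ satisfy $J_G\equiv\tau$. Let $h$ be
admissible, let $P_h=\Pi_h\circ G$, and let $V\subset U$ be bounded open sets.
\begin{itemize}
\item[(a)] If $w\in P_h(U)\setminus P_h(\partial U)$, then $\deg(P_h,U,w)\geq1$.
\item[(b)] If $w\notin P_h(\partial U\cup\partial V)$, then
$\deg(P_h,V,w)\leq\deg(P_h,U,w)$.
\item[(c)] For every ball $B$ we have $\int\deg(P_0,B,w)\,dw=c|B|$. In
particular, $P_0(B)\setminus P_0(\partial B)\neq\varnothing$.
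\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a smooth $\psi\geq0$ with $\int\psi=1$ and $\psi(w)>0$, supported in a
closed ball about $w$ that misses $P_h(\partial U)$. For small $\eps$, formulas
\eqref{cov} and \eqref{P1} give
$$
\deg(P_h,U,w)=\int_U\psi(\Pi_h\circ G_\eps)\,
\big\langle J_G^\eps,\lambda_{A+D^2h(x(G_\eps))}\big\rangle\,dp .
$$
Here $G_\eps\to G$ uniformly and $J_G^\eps\to\tau$ weakly-$*$. Hence the degree
equals $\int_U\psi(P_h)\langle\tau,\lambda_{A+D^2h(x(G))}\rangle\,dp$. This
integrand is continuous and nonnegative, and it is positive on $P_h^{-1}(w)$. So
the degree is a positive integer.

(b) The difference of the two degrees is $\deg(P_h,U\setminus\overline V,w)$,
which is nonnegative by (a).

(c) Let $D_\eps=\deg(\Pi_0\circ G_\eps,B,\cdot)$. For
$\psi\in C_c^\infty(\R^{n+1})$ the form
$\Pi_0^*(\psi\,dw)=\theta\wedge(\psi\circ\Pi_0)\lambda_A$ is closed. By
\eqref{cov} and Lemma~\ref{cauchy},
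$$
\Big|\int\psi\,(D_\eps-D_{\eps'})\,dw\Big|\leq C\|\psi\|_\infty\,\eps
\qquad\text{for }\eps'<\eps,
$$
with $C$ independent of $\psi$. Thus $D_\eps$ converges in $L^1$ (compare
\cite{Olb} and \cite[Section~5]{HMS}). It also converges to $\deg(P_0,B,\cdot)$
pointwise off the null set $P_0(\partial B)$. Finally,
$\int D_\eps\,dw=\int_B\langle J_G^\eps,\lambda_A\rangle\,dp\to c|B|$.
\end{proof}

\subsection{Proof of Theorem~\ref{zero}}
Suppose that $J_F\neq0$ on a set of positive measure. Proposition~\ref{jac} gives
$G\in C^{0,\gamma}(\R^{n+1};\Hh^n)$ with $J_G\equiv\tau\neq0$. By
Lemma~\ref{alg}(b), $c=\langle\tau,\lambda_A\rangle\neq0$ for some symmetric $A$.
A reflection of the domain changes the sign of $\tau$, so we may assume $c>0$ and
use the notation of Section~\ref{const}. Let $\ell=(y-Ax)_1$. This is a component
of $\Pi_0$. It is also a homomorphism $\Hh^n\to\R$, and
$\ell\circ\delta_\rho=\rho\ell$.

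\medskip
\noindent\emph{Step 1. A blow-up in a half-space, with bounded degrees.}
We construct an integer $N_0$ and $G'\in C^{0,\gamma}(\R^{n+1};\Hh^n)$ such that
\begin{equation}\label{half}
J_{G'}\equiv\tau,\qquad G'(0)=0,\qquad\ell\circ G'\leq0,
\end{equation}
and such that the mappings $P_h'=\Pi_h\circ G'$ satisfy
\begin{equation}\label{bdd}
\deg(P_h',V,w)\leq N_0
\end{equation}
for all admissible $h$, all bounded open $V$ and all $w\notin P_h'(\partial V)$.

Let $U$ be a ball. By Lemma~\ref{pos}(c), the open set
$\{p\in U:P_0(p)\notin P_0(\partial U)\}$ is nonempty. Let $\overline B(p_0,s)$
be a closed ball in it. For large $M$, the function $\ell(G(p))-M|p-p_0|^2$
attains its maximum over $\overline B(p_0,s)$ at an interior point $q$. Replace
$G$ by $G^{q,1}$ and $U$ by $U-q$. By \eqref{scale} and \eqref{P4} we then have
$$
J_G\equiv\tau,\quad G(0)=0,\quad0\in U,\quad0\notin P_0(\partial U),\quad
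\ell(G(p))\leq C|p|\ \text{ near }0 .
$$
Put $N_0=\deg(P_0,U,0)$, and let $G'=\lim_iG^{0,r_i}$ be a blow-up of $G$ at $0$.
For fixed $p$ and small $r$ we have $\ell(G^{0,r}(p))\leq Cr^{1-\gamma}|p|$.
Since $\gamma<1$, this and Proposition~\ref{jac} give \eqref{half}.

To prove \eqref{bdd}, fix $h$, $V$ and $w$. Let $r=r_i$ with $i$ large, so that
$rV\subset U$, and let $\rho=r^\gamma$. By \eqref{P3} and Lemma~\ref{pos}(b),
\begin{align*}
\deg(P_h',V,w)&=\deg(\Pi_h\circ G^{0,r},V,w)\\
&=\deg(P_{h_\rho},rV,S_\rho w)\leq\deg(P_{h_\rho},U,S_\rho w).
\end{align*}
As $i\to\infty$, $h_\rho\to0$ in $C^1$. Hence $P_{h_\rho}\to P_0$ uniformly on
$\overline U$, and also $S_\rho w\to0$. So the last degree equals $N_0$ for large
$i$.

\medskip
Let $Z=(P_0')^{-1}(0)$. The next two steps show that $Z$ is finite.

\medskip
\noindent\emph{Step 2. The set $G'(Z)$ has at most $N_0$ points.}
Suppose that $p_1,\dots,p_N\in Z$ have distinct images under $G'$. A point of
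$\Pi_0^{-1}(0)$ is determined by its $x$-coordinate, so the points
$x(G'(p_i))\in\R^n$ are distinct. Fix functions $\chi_i\in C_c^\infty(\R^n)$ with
disjoint supports such that $\chi_i=1$ near $x(G'(p_i))$.

For small $s$, the balls $B_i=B(p_i,s)$ have disjoint closures and $\chi_i=1$
near $x(G'(\overline B_i))$. By Lemma~\ref{pos}(c), applied to $G'$, we can choose
$$
w_i=(b^i,a^i)\in P_0'(B_i)\setminus P_0'(\partial B_i).
$$
As $s\to0$ we have $w_i\to P_0'(p_i)=0$, while the $\chi_i$ stay fixed. Therefore
$$
h(x)=\sum_{i=1}^N\chi_i(x)\,(b^i+a^i\cdot x)
$$
is admissible for small $s$. By \eqref{P2}, $P_h'=P_0'-w_i$ on $\overline B_i$.
Now \eqref{bdd} and Lemma~\ref{pos}(a) give
$$
N_0\geq\deg\Big(P_h',\bigcup_iB_i,0\Big)=\sum_{i=1}^N\deg(P_0',B_i,w_i)\geq N .
$$

\medskip
\noindent\emph{Step 3. The fibers of $G'$ are finite.}
Suppose that $G'$ takes the same value $g$ at distinct points $p_1,\dots,p_N$.
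Let $V$ be the union of the balls $B(p_i,s)$, with $s$ so small that their
closures are disjoint. Then $G'(V)\subset\overline B_K(g,\Lambda s^\gamma)$. By
Lemma~\ref{pos}(c), \eqref{bdd} and \eqref{P5},
$$
Nc\,|\B^{n+1}|\,s^{n+1}=\int\deg(P_0',V,w)\,dw
\leq N_0C_A(\Lambda s^\gamma)^{n+2}=N_0C_A\Lambda^{n+2}s^{n+1}.
$$
This bounds $N$.

\medskip
\noindent\emph{Step 4. Conclusion.}
The set $Z$ is finite and contains $0$. Choose a ball $B$ about $0$ with
$Z\cap\partial B=\varnothing$. By Lemma~\ref{pos}(a), $\deg(P_0',B,0)\geq1$, so
$P_0'(B)$ contains a neighborhood of $0$. This is impossible, because the
component $\ell\circ G'$ of $P_0'$ is nonpositive by \eqref{half}.\qed

\section{Degree and the non-embedding theorem}\label{S4}

\begin{theorem}\label{degree}
Let $\gamma_n\leq\gamma\leq1$, let $U\subset\R^{n+1}$ be bounded and open, and
let $F\in C^{0,\gamma}(\overline U;\Hh^n)$. If $\Psi:\Hh^n\to\R^{n+1}$ is
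continuous, then
$$
\deg(\Psi\circ F,U,w)=0\qquad\text{for all }w\notin\Psi(F(\partial U)).
$$
\end{theorem}

\begin{remark}
For $\gamma>\gamma_n$ this is essentially known; see \cite{Gromov,HS,HMS}, and
\cite{Zust} for $n=1$. The new case is $\gamma=\gamma_n$. The decomposition
\eqref{rumin} below is the one behind the Rumin complex \cite{Rumin}; see also
\cite[Section~2.4]{HMS}.
\end{remark}

\begin{proof}
We may assume that $\gamma=\gamma_n$ and, by approximation, that $\Psi$ is
smooth. Choose an open set $V\Subset U$ with smooth boundary that contains the
compact set $(\Psi\circ F)^{-1}(w)$. Let $\psi$ be a smooth function of integral
one, supported in a closed ball about $w$ that misses $\Psi(F(\partial V))$. The
form $\kappa=\Psi^*(\psi\,dw)$ is closed. By excision and \eqref{cov},
$\deg(\Psi\circ F,U,w)=\int_VF_\eps^*\kappa$ for all small $\eps$.

Expand $\kappa$ in the coframe $dx_j,dy_j,\theta$. By Lemma~\ref{alg}(a),
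$\kappa=\theta\wedge\kappa_1+\omega\wedge\beta$, where the smooth forms
$\kappa_1$ and $\beta$ involve only the $dx_j$ and $dy_j$. Since
$\omega\wedge\beta=d(\theta\wedge\beta)+\theta\wedge d\beta$, we obtain
\begin{equation}\label{rumin}
\kappa=\theta\wedge\xi+d(\theta\wedge\beta),
\end{equation}
where $\xi$ also involves only the $dx_j$ and $dy_j$. Moreover,
$0=\theta\wedge d\kappa=\theta\wedge\omega\wedge\xi$, so $\xi$ takes values in
$\cP$. Thus
$$
\int_VF_\eps^*\kappa=\int_V\langle J_F^\eps,\xi\circ F_\eps\rangle\,dp
+\int_{\partial V}F_\eps^*(\theta\wedge\beta).
$$
The first term tends to $\int_V\langle J_F,\xi\circ F\rangle\,dp$, which is zero
by Theorem~\ref{zero}. By Lemma~\ref{moll}, the second is bounded by
$C\eps^{2\gamma-1+(n-1)(\gamma-1)}=C\eps^{1-\gamma}$, which tends to zero.
\end{proof}

\begin{corollary}\label{embed}
No mapping $F\in C^{0,\gamma_n}(\overline\B^{n+1};\Hh^n)$ is injective on
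$\Sph^n$. In particular, there is no locally $\frac23$-H\"older homeomorphism
from $\R^3$ onto $\Hh^1$.
\end{corollary}

\begin{proof}
Otherwise extend $(F|_{\Sph^n})^{-1}$ to a continuous $\Psi:\Hh^n\to\R^{n+1}$ by
the Tietze theorem. Then $\deg(\Psi\circ F,\B^{n+1},0)=1$, which contradicts
Theorem~\ref{degree}.
\end{proof}

\begin{remark}
In \cite{HS} and \cite[Section~8]{HMS} this is proved under the additional
assumption that $|F(p)-F(q)|=o(|p-q|^{\gamma_n})$ uniformly as $|p-q|\to0$.
\end{remark}

\section{Extension of H\"older continuous mappings}\label{S5}

\begin{theorem}\label{ext}
Let $0<\gamma<\gamma_n$, $m\geq1$ and $E\subset\R^m$. Every
$f\in C^{0,\gamma}(E;\Hh^n)$ has an extension $F\in C^{0,\gamma}(\R^m;\Hh^n)$
with $[F]_\gamma\leq C(m,n,\gamma)[f]_\gamma$.
\end{theorem}

\begin{remark}
The case $n=1$, $m=2$ is contained in \cite[Theorem~1.1]{WY}.
Section~\ref{selfsim} follows the scheme of \cite[Theorem~1.2]{WY}, which treats
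$\Hh^1$. In particular, the form of the mapping $Q$ and the way its iterates are
estimated are due to Wenger and Young.
\end{remark}

\subsection{Filling inequalities}
The subgroup $\Gamma=\Z^{2n+1}$ is a cocompact lattice in $\Hh^n$, and
$\delta_L\Gamma\subset\Gamma$ for integers $L\geq2$. Lift a smooth triangulation
of $\Gamma\backslash\Hh^n$ to a triangulation $X$ of $\Hh^n$. Then $\Gamma$ acts
freely on the simplices, with finitely many orbits. Let $d_X$ be the path metric
in which all simplices are regular with side one. It is bi-Lipschitz equivalent
to a left invariant Riemannian distance. Consequently each dilation is Lipschitz
for $d_X$, and
\begin{equation}\label{QI}
d_X\leq Cd_K,\qquad d_K\leq Cd_X+C .
\end{equation}
The \emph{norm} of an integral simplicial chain is the sum of the absolute values
of its coefficients. Put
$$
e_j=j\quad\text{for }1\leq j\leq n,\qquad e_j=j+1\quad\text{for }n<j\leq2n+1 .
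$$
The exponent $\gamma_n$ enters through the identity $\max_je_j/j=1/\gamma_n$.

\begin{lemma}\label{fill}
There is $C$ such that the following holds for all $v\geq1$.
\begin{itemize}
\item[(a)] A closed edge path of length at most $v$ is homotopic in $X^{(1)}$ to
a product of at most $Cv^{e_2}$ conjugates of boundaries of oriented triangles.
\item[(b)] For $3\leq j\leq2n+1$, an integral simplicial $(j-1)$-cycle of norm at
most $v$ bounds an integral simplicial $j$-chain of norm at most
$Cv^{e_j/e_{j-1}}$.
\end{itemize}
\end{lemma}

Part (a) says that the Dehn function is at most cubic for $n=1$
\cite[Chapter~8]{Ep} and at most quadratic for $n\geq2$ \cite{All}. Part (b) is
due to Young: see \cite{Y1} for $j\leq n+1$ and \cite[Theorem~1]{Y2} for
$j\geq n+2$. The Lipschitz and simplicial forms of these inequalities are
equivalent by the deformation theorem; see \cite[Section~2.1]{Y2}.

\subsection{A self-similar mapping}\label{selfsim}

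\begin{lemma}\label{Q}
There is $C_0\geq1$ such that for every integer $L\geq2$ there is a Lipschitz
mapping $Q:X\to X$ satisfying
\begin{equation}\label{equiv}
Q(zg)=\delta_L(z)Q(g)\qquad\text{for }z\in\Gamma,\ g\in X,
\end{equation}
whose iterates satisfy $\Lip(Q^i)\leq C(L)\mu^i$ for all $i\geq0$, where
$\mu=C_0L^{1/\gamma_n}$.
\end{lemma}

\begin{proof}
In the construction of $Q$, the constants $C$ do not depend on $L$. We define $Q$
by induction over the skeleta, on one simplex in each orbit, and extend it by
\eqref{equiv}. Vertices will go to vertices, and for $j\geq1$ we will have:
\begin{itemize}
\item[$(*_j)$] The interior of each $j$-simplex $\sigma$ contains at most
$CL^{e_j}$ disjoint closed regular $j$-simplices. Each of them is mapped onto a
$j$-simplex of $X$ by a similarity of ratio at most $CL^{e_j/j}$. The rest of
$\sigma$ is mapped into $X^{(j-1)}$.
\end{itemize}

Send a vertex $g$ to a vertex nearest to $\delta_Lg$. By \eqref{QI}, the images
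of adjacent vertices are joined by an edge path of length at most $CL$. Map the
edge along this path, pausing at the vertices. This gives $(*_1)$.

Let $j\geq2$, assume $(*_{j-1})$, and let $\sigma$ be an oriented $j$-simplex. We
claim that the class of $Q|_{\partial\sigma}$ in $\pi_{j-1}(X^{(j-1)})$ is a sum
of the boundaries of oriented $j$-simplices $\tau_1,\dots,\tau_N$, repetitions
allowed, with $N\leq CL^{e_j}$. For $j=2$, ``sum'' means a product of conjugates,
and the claim follows from Lemma~\ref{fill}(a). For $j\geq3$, the skeleton
$X^{(j-1)}$ of the contractible complex $X$ is $(j-2)$-connected. So the Hurewicz
theorem identifies $\pi_{j-1}(X^{(j-1)})$ with the group of simplicial
$(j-1)$-cycles. By $(*_{j-1})$, the cycle of $Q|_{\partial\sigma}$ has norm at
most $CL^{e_{j-1}}$, and Lemma~\ref{fill}(b) gives the claim.

Place $N$ disjoint regular simplices $\sigma_i$ of side $C^{-1}L^{-e_j/j}$ in the
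interior of $\sigma$. Map $\sigma_i$ onto $\tau_i$ by an orientation preserving
similarity. The region $\sigma\setminus\bigcup_i\inte\sigma_i$ is obtained from
its boundary by attaching $N$ arcs, which join $\partial\sigma$ to the
$\partial\sigma_i$, and one $j$-cell. Map the arcs to paths in $X^{(j-1)}$, using
the conjugating paths if $j=2$. By the claim, the mapping then extends over the
$j$-cell with values in $X^{(j-1)}$. Its image lies in a finite subcomplex, which
is a Lipschitz neighborhood retract of a Euclidean space. So the extension can be
replaced by a Lipschitz one with the same boundary values. This proves $(*_j)$.

There are finitely many orbits of simplices, so $M=\max\{1,\Lip Q\}$ is finite.
It may depend on $L$ in any way. Choose $C_0$ so that all the ratios in $(*_j)$
are at most $\mu$.

Let $c$ be a Lipschitz curve in $X$. Denote by $v_l(t)$ the metric speed of
$Q^l\circ c$, and by $\sigma_l(t)$ the open simplex containing $Q^l(c(t))$. For
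almost every $t$ all these speeds exist and, for each $l$, the point $t$ is not
isolated in $\{t':\sigma_l(t')=\sigma_l(t)\}$. Fix such a $t$. The dimension of
$\sigma_l(t)$ is nonincreasing in $l$. There are three cases for the step from
$l$ to $l+1$.

If the dimension stays the same and is positive, then $Q^l(c(t))$ is interior to
one of the small simplices in $(*_j)$. Near an interior point of a simplex, $d_X$
restricts to the Euclidean distance of that simplex. Computing the speeds along
the times $t'$ gives $v_{l+1}(t)\leq\mu v_l(t)$. If the dimension stays zero,
both speeds vanish. If the dimension drops, then $v_{l+1}(t)\leq Mv_l(t)$, and
this happens for at most $2n+1$ values of $l$.

Hence $v_i\leq M^{2n+1}\mu^iv_0$ almost everywhere. Since $d_X$ is a path metric,
$\Lip(Q^i)\leq M^{2n+1}\mu^i$.
\end{proof}

The next lemma provides H\"older approximations of the identity at all scales
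$\rho$.

\begin{lemma}\label{R}
Let $0<\gamma<\gamma_n$. There are an integer $L\geq2$ and a mapping
$R:\Hh^n\times(0,\infty)\to\Hh^n$ such that
\begin{itemize}
\item[(a)] $R(\delta_Lg,L\rho)=\delta_LR(g,\rho)$;
\item[(b)] $d_K(R(g,\rho),g)\leq C\rho$;
\item[(c)] if $\rho,\rho'\in[L^{-1},L^2]$ and $d_X(g,g')\leq D$, then
$$
d_K(R(g,\rho),R(g',\rho'))\leq C(D)\big(d_X(g,g')+|\rho-\rho'|\big)^\gamma .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Since $\gamma<\gamma_n$, we can fix $L$ so large that $\mu^\gamma\leq L$.
Constants may now depend on $L$. For $s\in[0,1]$ let $Q_s=(1-s)\delta_L+sQ$.
Left translations are affine, so each $Q_s$ satisfies \eqref{equiv}. By
cocompactness, $(g,s)\mapsto Q_s(g)$ is Lipschitz from $X\times[0,1]$ to $X$, and
\begin{equation}\label{disp}
d_K(Q_s(g),\delta_Lg)\leq C .
\end{equation}
In particular, $d_K(\delta_{L^{-i-1}}Q^{i+1}g,\delta_{L^{-i}}Q^ig)\leq CL^{-i}$.
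So $\Phi=\lim_i\delta_{L^{-i}}\circ Q^i$ exists, and
\begin{equation}\label{Phi}
d_K(\Phi(g),\delta_{L^{-i}}Q^ig)\leq CL^{-i}\quad(i\geq0),
\qquad\Phi\circ Q=\delta_L\circ\Phi .
\end{equation}
Suppose that $\mu^{-i-1}<d_X(g,g')\leq\mu^{-i}$ with $i\geq0$. Then
$d_K(Q^ig,Q^ig')\leq C$ by Lemma~\ref{Q} and \eqref{QI}. Therefore
$$
d_K(\Phi(g),\Phi(g'))\leq CL^{-i}\leq C\mu^{-i\gamma}\leq Cd_X(g,g')^\gamma .
$$
By subdividing a path, the same bound holds for $d_X(g,g')\leq D$, with a
constant $C(D)$.

Let $\Phi_s=\delta_{1/L}\circ\Phi\circ Q_s$. Then
$\Phi_0=\delta_{1/L}\circ\Phi\circ\delta_L$ and $\Phi_1=\Phi$. Hence the formula
$$
R(g,L^{i-1+s})=\delta_{L^i}\Phi_s(\delta_{L^{-i}}g),\qquad i\in\Z,\ s\in[0,1],
$$
is consistent at the integer powers of $L$, and it satisfies (a). By \eqref{disp}
and the case $i=0$ of \eqref{Phi}, $d_K(\Phi_s(g),g)\leq C$. This gives (b).
Part (c) involves only $i=0,1,2$. It follows from the H\"older estimate for
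$\Phi$ and the Lipschitz continuity of $Q_s$ and of the dilations.
\end{proof}

\subsection{Proof of Theorem~\ref{ext}}
We may assume that $E$ is nonempty and closed, and that $f$ is not constant.
After a dilation, $[f]_\gamma=1$. Let $r(p)=\dist(p,E)$. Take a Whitney partition
of unity $\{\varphi_i\}$ on $\R^m\setminus E$ and points $q_i\in E$ such that
$$
\sum_i|\nabla\varphi_i(p)|\leq\frac C{r(p)},\qquad
|q_i-p|\leq Cr(p)\quad\text{for }p\in\supp\varphi_i .
$$
Define $F=f$ on $E$. Outside $E$ put
$$
\tilde f=\sum_i\varphi_if(q_i),\qquad F(p)=R\big(\tilde f(p),r(p)^\gamma\big).
$$

Fix $p\notin E$, a nearest point $\bar p\in E$, and $l\in\Z$ with
$L^l\leq r(p)^\gamma<L^{l+1}$. On the ball $B=B(p,r(p)/2)$ we have
$$
\delta_{L^{-l}}\big(f(\bar p)^{-1}\tilde f\big)
=\sum_i\varphi_i\,\delta_{L^{-l}}\big(f(\bar p)^{-1}f(q_i)\big).
$$
The points averaged on the right lie in a fixed bounded set. So this mapping is
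bounded by $C$ and is $C/r(p)$-Lipschitz in the Euclidean metric. The first
property and Lemma~\ref{R}(b) give
\begin{equation}\label{far}
d_K(F(p),f(\bar p))\leq Cr(p)^\gamma .
\end{equation}
Since $d_X$ is comparable to a left invariant Riemannian distance, the two
properties also show that $\delta_{L^{-l}}\circ\tilde f:B\to X$ is
$C/r(p)$-Lipschitz. The function $L^{-l}r^\gamma$ is $C/r(p)$-Lipschitz on $B$,
with values in $[L^{-1},L^2]$. Lemma~\ref{R}(a) and (c) now give
$$
d_K(F(p),F(q))\leq CL^l\Big(\frac{|p-q|}{r(p)}\Big)^\gamma\leq C|p-q|^\gamma
\qquad\text{for }q\in B.
$$
It remains to consider pairs with $|p-q|\geq\frac12\max\{r(p),r(q)\}$. For them
$|\bar p-\bar q|\leq5|p-q|$. The H\"older estimate then follows from the triangle
inequality and \eqref{far}, which holds trivially on $E$.\qed

\section{H\"older homotopy groups}\label{S6}

\subsection{The main theorem}
As in \cite[Section~10]{HMS}, an element of $\pi_k^\gamma(\Hh^n)$ is a class of
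$\gamma$-H\"older mappings $[0,1]^k\to\Hh^n$ that equal the base point near the
boundary, modulo $\gamma$-H\"older homotopies through such mappings. We regard
these as mappings of $\Sph^k$. A mapping that represents zero has a
$\gamma$-H\"older extension to $\overline\B^{k+1}$.

The homotopy groups of a finite polyhedron $Y$ can be computed with Lipschitz
mappings and homotopies. So a Lipschitz mapping $Y\to\Hh^n$ induces homomorphisms
$\pi_k(Y)\to\pi_k^\gamma(\Hh^n)$. We apply this to the standard Legendrian sphere
$$
\phi:\Sph^n\subset\R\times\R^n\to\Hh^n,\qquad
\phi(z_0,z)=\big(z,\,-z_0z,\,\tfrac13z_0^3\big).
$$
This mapping is smooth and injective, and $\phi^*\theta=0$. Hence it is Lipschitz
as a mapping into $\Hh^n$.

\begin{theorem}\label{main}
Let $n\geq1$. If $0<\gamma<\frac{n+1}{n+2}$, then $\pi_k^\gamma(\Hh^n)=0$ for all
$k\geq1$. If $\frac{n+1}{n+2}\leq\gamma\leq1$, then the following hold.
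\begin{itemize}
\item[(a)] The homomorphism $\phi_*:\pi_n(\Sph^n)\to\pi_n^\gamma(\Hh^n)$ is
injective.
\item[(b)] If $n$ is even and $g\in\pi_{2n-1}(\Sph^n)$ has nonzero Hopf
invariant, then $\phi_*g$ has infinite order in $\pi_{2n-1}^\gamma(\Hh^n)$.
\item[(c)] If $n=2$, then $\phi_*:\pi_k(\Sph^2)\to\pi_k^\gamma(\Hh^2)$ is
injective for all $k\geq2$.
\item[(d)] For every $l\geq0$, the group $\pi^\gamma_{n+l(n-1)}(\Hh^n)$ contains
an element of infinite order.
\end{itemize}
\end{theorem}

\begin{remark}
The first assertion and (d) give \eqref{new2}, and hence \eqref{new}. Part (b)
shows that the mappings used in \cite{HST,HMS} already attain the sharp range.
For $\gamma\geq\gamma_n$, the theorem makes no claim about degrees $k$ other than
$n+l(n-1)$.
\end{remark}

\subsection{Wedges of Eilenberg--MacLane spaces}
Let $\cK$ be a $K(\Z,n)$ obtained from $\Sph^n$ by attaching cells of dimension
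at least $n+2$. Let $W_r$ and $\cK_r$ be the wedges of $r$ copies of $\Sph^n$ and
of $\cK$, and let $\jmath:W_r\to\cK_r$ be the inclusion. Although $\cK$ has no
homotopy above degree $n$, the wedge $\cK_r$ does when $n,r\geq2$. This is what
makes the next result useful.

\begin{proposition}\label{obstr}
Let $\gamma_n\leq\gamma\leq1$. Suppose that $f:\Sph^k\to\Hh^n$ has an extension
$F\in C^{0,\gamma}(\overline\B^{k+1};\Hh^n)$. Then for every continuous
$\psi:f(\Sph^k)\to W_r$, the mapping $\jmath\circ\psi\circ f:\Sph^k\to\cK_r$ is
null-homotopic.
\end{proposition}

\begin{remark}
Replacing $(n+1)$-cells by copies of $K(\Z,n)$ is the device of Edwards and Walsh
from cohomological dimension theory \cite{Walsh}. Dimension theory was applied to
Lipschitz homotopy groups of $\Hh^n$ by Haj\l{}asz \cite{H}, who proved that
$\pi_{n+1}^1(\Hh^n)\neq0$ for $n\geq2$.
\end{remark}

\begin{proof}
Take disjoint closed unit balls $D_1,\dots,D_r\subset\R^{n+1}$, and let
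$Y=\R^{n+1}\setminus\bigcup_i\inte D_i$. Form $\widehat Y$ by gluing to $Y$, for
each $i$, a copy $\cK^i$ of $\cK$ along $\partial D_i=\Sph^n$. The space $Y$
deformation retracts onto the spheres $\partial D_i$ joined by arcs to a common
point. This gives a homotopy equivalence $e:W_r\to Y$, which we may take to have
image disjoint from the $D_i$, and which extends to a homotopy equivalence
$\cK_r\to\widehat Y$. So it suffices to contract $e\circ\psi\circ f$ in
$\widehat Y$.

Extend $e\circ\psi$ to $\R^{2n+1}$ by the Tietze theorem, and approximate the
extension by a smooth $\Psi:\R^{2n+1}\to\R^{n+1}$. If the approximation is close
enough, $\Psi\circ f$ is homotopic to $e\circ\psi\circ f$ in
$\R^{n+1}\setminus\bigcup_iD_i$. Identify $\overline\B^{k+1}$ with a simplex
$\Delta$ by a bi-Lipschitz map, and put $H=\Psi\circ F$. We must extend
$H|_{\partial\Delta}$ to a mapping $\Delta\to\widehat Y$.

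Subdivide $\Delta$ so that the image under $H$ of each simplex has diameter less
than $\frac12$. Since $H$ is $\gamma$-H\"older, the image of the $n$-skeleton has
measure zero. Choose $z_i$ outside this image, at distance less than $\frac12$
from the center of $D_i$. Let $\varrho:\R^{n+1}\setminus\{z_1,\dots,z_r\}\to Y$
be the retraction that projects $D_i\setminus\{z_i\}$ radially from $z_i$ onto
$\partial D_i$.

Let $T_0$ be the union of the closed simplices whose images contain none of the
$z_i$. It contains $\partial\Delta$ and the $n$-skeleton. For $i\geq1$, let $T_i$
be the union of the closed simplices whose images contain $z_i$. Then
$H(T_i)\subset\inte D_i$, so $T_1,\dots,T_r$ are pairwise disjoint. The mapping
$\varrho\circ H$ is defined on $T_0$, it equals $H$ on $\partial\Delta$, and it
sends $T_0\cap T_i$ into $\partial D_i\subset\cK^i$.

We extend it over each $T_i$ with values in $\cK^i$. If $\sigma\subset T_i$ is an
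$(n+1)$-simplex, then $\varrho\circ H:\partial\sigma\to\partial D_i$ has degree
$\pm\deg(H,\inte\sigma,z_i)$. This is zero by Theorem~\ref{degree}, applied to
$F|_\sigma$. So the mapping extends over the $(n+1)$-skeleton of $T_i$. It
extends over the remaining simplices because $\pi_j(\cK^i)=0$ for $j>n$. Since
$T_1,\dots,T_r$ are disjoint, the extensions fit together.
\end{proof}

We need two classical results. Let $Y_1$ and $Y_2$ be simply connected CW
complexes. For $a\in\pi_p(Y_1)$, write $\hat a:\Sph^{p-1}\to\Omega Y_1$ for its
adjoint, and similarly for $Y_2$.

\begin{lemma}\label{top}
{\rm(a) (Ganea \cite{Ganea})} The homotopy fiber of $Y_1\vee Y_2\to Y_1\times Y_2$
is $\Sigma(\Omega Y_1\wedge\Omega Y_2)$. Its map to $Y_1\vee Y_2$ is injective on
homotopy groups. For $a\in\pi_p(Y_1)$ and $b\in\pi_q(Y_2)$, this map sends
$\Sigma(\hat a\wedge\hat b)$ to the Whitehead product $[a,b]$, up to sign.

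{\rm(b) (Cartan--Serre; see \cite[Appendix]{MM})} If $a\in\pi_p(Y_1)$ has
infinite order, then $\hat a$ is nonzero on reduced rational homology.
\end{lemma}

\subsection{Proof of Theorem~\ref{main}}
Let $\gamma<\gamma_n$. Suppose that $f\in C^{0,\gamma}([0,1]^k;\Hh^n)$ equals the
base point on a neighborhood $N$ of the boundary. Consider the mapping that
equals $f$ on $\{0\}\times[0,1]^k$ and equals the base point on
$(\{1\}\times[0,1]^k)\cup([0,1]\times N)$. It is $\gamma$-H\"older, and
Theorem~\ref{ext} extends it to a null-homotopy of $f$.

From now on let $\gamma\geq\gamma_n$. Suppose that $\Theta:Y\to\Hh^n$ is a
Lipschitz mapping of a finite polyhedron and $\psi:\Theta(Y)\to W_r$ is
continuous. By Proposition~\ref{obstr}, in every degree we have
\begin{equation}\label{ker}
\ker\Theta_*\subset\ker(\jmath\circ\psi\circ\Theta)_* .
\end{equation}
We write $\iota_i\in\pi_n(W_r)$ for the class of the $i$-th sphere, and
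$\nu:\Sph^n\to W_2$ for the pinch map, which represents $\iota_1+\iota_2$.

\medskip
(a) Apply \eqref{ker} with $\Theta=\phi$, $r=1$ and $\psi=\phi^{-1}$. The
inclusion $\Sph^n\to\cK$ is an isomorphism on $\pi_n$.

\medskip
(b) Apply \eqref{ker} with $\Theta=\phi$, $r=2$ and $\psi=\nu\circ\phi^{-1}$. If
$\phi_*g=0$, then $\jmath\circ\nu\circ g$ is null-homotopic. So $\jmath\circ\nu$
extends to the mapping cone $\Sph^n\cup_g\B^{2n}$. Let
$c_1,c_2\in H^n(\cK_2;\Z)$ be the fundamental classes of the two summands. Both
pull back to the generator $c$ of the $n$-th cohomology of the cone. As
$c_1\smile c_2=0$ in a wedge, we get $c\smile c=0$. Thus the Hopf invariant of
$g$ is zero. Since the Hopf invariant is a homomorphism to $\Z$, applying this to
the multiples of $g$ proves (b).

\medskip
(c) By (a) we may assume $k\geq3$. With the same choices as in (b), it suffices
to show that $\jmath\circ\nu$ is injective on $\pi_k$. Take
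$\cK=\mathbb{CP}^\infty$. The adjoint $\Sph^1\to\Omega\cK$ of the inclusion
$\Sph^2\subset\cK$ is a homotopy equivalence. By Lemma~\ref{top}(a), the mapping
$\jmath\circ[\iota_1,\iota_2]:\Sph^3\to\cK_2$ is therefore injective on all
homotopy groups. Let $\mathsf h:\Sph^3\to\Sph^2$ be the Hopf fibration. In
$\pi_3(W_2)$ we have
$$
\nu\circ\mathsf h=\iota_1\circ\mathsf h+\iota_2\circ\mathsf h\pm[\iota_1,\iota_2];
$$
see \cite[Chapter~XI]{Wh}. Since $\pi_3(\cK)=0$, the first two terms vanish in
$\cK_2$. Hence $\jmath\circ\nu\circ\mathsf h$ is injective on all homotopy
groups. It remains to recall that $\mathsf h_*:\pi_k(\Sph^3)\to\pi_k(\Sph^2)$ is
an isomorphism for $k\geq3$.

\medskip
(d) For $n=1$ this is (a), so let $n\geq2$ and $r=l+1$. Define
$$
a_1=\iota_1,\qquad a_{i+1}=[a_i,\iota_{i+1}]\in\pi_{n+i(n-1)}(W_{i+1}).
$$
Suppose that $a\in\pi_p(Y_1)$ and $b\in\pi_q(Y_2)$ have infinite order. By
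Lemma~\ref{top}(b) and the K\"unneth formula, $\Sigma(\hat a\wedge\hat b)$ is
nonzero on reduced rational homology. So it has infinite order, and by
Lemma~\ref{top}(a) so does $[a,b]$ in $Y_1\vee Y_2$. Since
$\cK_{i+1}=\cK_i\vee\cK$, induction shows that $\jmath_*a_r$ has infinite order.

By \eqref{ker}, it now suffices to find a Lipschitz $\Theta:W_r\to\Hh^n$ and a
continuous $\psi:\Theta(W_r)\to W_r$ such that $\psi\circ\Theta$ is homotopic to
the identity. Take disjoint left translates $\Sigma_1,\dots,\Sigma_r$ of
$\phi(\Sph^n)$, and join each of them to the origin by a Lipschitz curve in
$\Hh^n$. On the $i$-th sphere of $W_r$, let $\Theta$ collapse the hemisphere
centered at the base point onto the $i$-th curve. Let it wrap the other
hemisphere once around $\Sigma_i$, sending the equator to the end of the curve.

The union of the curves is compact and has finite length. Since $n\geq2$, it
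misses some closed $n$-disc $O_i\subset\Sigma_i$ for each $i$. Let $\psi$ send
everything outside the interiors of the $O_i$ to the base point, and identify
$O_i/\partial O_i$ with the $i$-th sphere of $W_r$. With suitable orientations,
$\psi\circ\Theta$ maps each sphere to itself with degree one, so it is homotopic
to the identity. Therefore $\Theta_*a_r$ has infinite order in
$\pi^\gamma_{n+l(n-1)}(\Hh^n)$.\qed

\end{document}
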